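# Hamilton decompositions of odd graphs and middle levels graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for all sufficiently large $k$, the odd graph $K(2k+1,k)$ has $\lfloor (k+1)/2\rfloor$ edge-disjoint Hamilton cycles, as conjectured by Meredith, Lloyd and Biggs. The same holds for the middle levels graph. We also determine asymptotically the logarithm of the number of Hamilton cycles in both graphs.

## 1. Introduction

The Kneser graph $K(n,k)$ has the $k$-subsets of $[n]$ as vertices, with disjoint sets adjacent. The *odd graph* is $O_k=K(2k+1,k)$. The *middle levels graph* $M_k$ is the inclusion graph of the $k$-subsets and $(k+1)$-subsets of $[2k+1]$. Both are $(k+1)$-regular.

**Previous results.** Mütze [10] proved that $M_k$ is Hamiltonian. Mütze, Nummenpalo and Walczak [11] proved that $O_k$ is Hamiltonian for $k\ge3$, and that both graphs have at least $2^{2^{k-6}}$ Hamilton cycles for $k\ge 6$. Merino, Mütze and Namrata [9] proved that $K(n,k)$ is Hamiltonian for all $n\ge 2k+1$, except for the Petersen graph.

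Recently Bradač and Janzer [2] showed that if $t$ exceeds a large constant, then $K(2k+t,k)$ has $\Omega(\Delta^{1-1/t})$ edge-disjoint Hamilton cycles, where $\Delta$ is its degree. Their method needs the degree to be a large power of the logarithm of the order, so it does not apply to $O_k$ or $M_k$.

Meredith and Lloyd [8] and Biggs [1] conjectured that $O_k$ has $\lfloor(k+1)/2\rfloor$ edge-disjoint Hamilton cycles for $k\ge3$; see also [11, Section 7]. To my knowledge, even two edge-disjoint Hamilton cycles were not known to exist for all large $k$, in either graph.

**New results.**

**Theorem 1.** *For all sufficiently large $k$, each of $O_k$ and $M_k$ has $\lfloor(k+1)/2\rfloor$ edge-disjoint Hamilton cycles. Thus each decomposes into Hamilton cycles and, if $k$ is even, one perfect matching.*

The threshold on $k$ is very large and is not computed here.

The order of $O_k$ is odd exactly when $k+1$ is a power of two. Together with Vizing's theorem, Theorem 1 therefore settles Biggs's edge-colouring problem for large $k$.

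**Corollary 2.** *For large $k$, the chromatic index of $O_k$ is $k+2$ if $k+1$ is a power of two, and $k+1$ otherwise.*

**Theorem 3.** *For $G\in\{O_k,M_k\}$, the number of Hamilton cycles of $G$ is $k^{(1-o(1))|V(G)|}$.*

**Method.** We construct a 2-factorization with planted switches, each of which merges two cycles of one factor without harming the others. Sections 3 and 4 show that random pairs of vertex sets carry exact, nearly uniform fractional perfect matchings, and that many of these can be rounded at once. Section 6 gives an approximate decomposition, and Section 7 absorbs what it leaves over.

Gluing cycles along hexagons comes from [3, 10, 11]. Combining an approximate decomposition with an absorber follows Kühn and Osthus [7]. Building paths from matchings between random layers is standard; see [2, Section 2]. The cut counting in Section 4 is in the spirit of Karger [6] and Sapozhenko [12].

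## 2. Preliminaries

Write $O=O_k$, $V=V(O)$, $N=|V|\le4^k$, $d=k+1$ and $\Lambda=\log d$. Asymptotics refer to $k\to\infty$. A number in $(0,1]$ is *moderate* if it is at least $\Lambda^{-O(1)}$.

### 2.1 The double cover

Let $M$ have vertices $v^+,v^-$ for $v\in V$, and edges $u^+v^-$ for adjacent $u,v$. Identifying $v^+$ with the set $v$ and $v^-$ with its complement shows that $M=M_k$. Since $O$ has odd girth $2k+1$, the projection $M\to O$ is an isomorphism on balls of bounded radius. We use it to transfer local notions between the two graphs.

Let $\Gamma(v)$ be the neighbourhood of $v$, and let $Pf(v)$ be the average of $f$ over $\Gamma(v)$. If $Q$ is a stochastic matrix supported on edges of $M$, with entries at most $d^{-1+o(1)}$, then
$$Q^{12}(u,v)\le d^{-6+o(1)}.\tag{1}$$
Indeed, at least six steps of a 12-step walk to $v$ decrease the Hamming distance to $v$, and each such step has at most 12 options.

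Let $e=uv$ be an edge. Each of the $k^2$ paths $u'uvv'$ lies on exactly one hexagon. The other halves of these hexagons are edge-disjoint paths from $u'$ to $v'$ avoiding $u$ and $v$. Their middle edges are pairwise disjoint, and we call them *opposite* to $e$.

Let $\operatorname{Hex}(e)$ be the set of edges that share a hexagon with $e$. It consists of the opposite edges and all edges meeting $\Gamma(u)\cup\Gamma(v)$. For a nonnegative function $\nu$ on edges, put
$$h(\nu)=\max_e\sum_{e'\in \operatorname{Hex}(e)}\nu(e').$$
An edge set $F$ is *$\delta$-sparse* if it has maximum degree at most $\delta d$ and $h(1_F)\le\delta d^2$.

### 2.2 A flow norm

For $f:V(M)\to\mathbb R$, let $\bar f$ be its mean and put $\mathcal E(f)=\sum_{uv\in E(M)}|f(u)-f(v)|$. Let $\|b\|_*$ be the least constant such that $|\langle b,f\rangle|\le\|b\|_*\,\mathcal E(f)$ for all $f$.

For a function $y$ on $E(M)$, put $\partial y(v^\pm)=\pm\sum_{e\ni v^\pm}y(e)$. We often use *integrality of flows*: if $b$ is integral and $\partial y=b$ has a solution within given integer bounds on the edges, then it has an integral solution within those bounds.

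The second eigenvalue of $M$ is $d-1$, so any set of $s\le N$ vertices has at least $s/2$ boundary edges. Applying this to level sets gives
$$\sum_v|f(v)-\operatorname{median}(f)|\le2\mathcal E(f).\tag{2}$$

Define
$$\omega_f(uv)=d^{-2}\sum_{u'\in\Gamma(u),\,v'\in\Gamma(v)}|f(u')-f(v')|,\qquad \operatorname{osc}_f(u)=d^{-1}\sum_{u'\in\Gamma(u)}|f(u')-Pf(u)|.$$
Join each pair $u',v'$ by the other half of its hexagon, or by a single edge if $u'=v$ or $v'=u$. These routes use each edge of $\operatorname{Hex}(uv)$ once. This and the triangle inequality give
$$\sum_e\nu(e)\omega_f(e)\le \frac{h(\nu)}{d^2}\mathcal E(f),\qquad |Pf(u)-Pf(v)|\le\omega_f(uv),\qquad \operatorname{osc}_f(u)\le2\omega_f(uv).\tag{3}$$

Call $X\subseteq V$ *uniform* if $\|P^{12}1_X-|X|/N\|_\infty=O(d^{-2})$.

**Lemma 4.**

(a) *If $\sum_v b(v)=0$, then $\|b\|_*\le24\|b\|_\infty/d+2\|P^{12}b\|_\infty$.*

(b) *If $|y|\le1$ and $y$ is supported on lifts of a $\delta$-sparse set, then $\|\partial y\|_*\le3\delta$.*

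(c) *If $X$ is uniform, then $\sum_{X^\pm}(f-\bar f)=O(\mathcal E(f)/d)$ for each sign. If also $P1_X\le\sigma$, where $\sigma\ge1/d$, then $\sum_{X^\pm}(Pf-\bar f)=O(\sigma\mathcal E(f)/d)$.*

*Proof.* (a) Write $\langle b,f\rangle=\langle b,f-P^{12}f\rangle+\langle P^{12}b,f-\operatorname{median}(f)\rangle$. Use $\|f-Pf\|_1\le2\mathcal E(f)/d$ and (2).

(b) We have
$$|f(u)-f(v)|\le\omega_f(uv)+\frac1d\sum_{u'\in\Gamma(u)}|f(u)-f(u')|+\frac1d\sum_{v'\in\Gamma(v)}|f(v)-f(v')|.$$
Sum over the support of $y$, using (3) and the degree bound.

(c) Apply (a) to $b=1_{X^\pm}-(|X|/N)1_{V^\pm}$ and to $Pb$. The means of $f$ on $V^+$ and $V^-$ differ by at most $\mathcal E(f)/(dN)$, and $|X|/N\le\sigma$. ∎

### 2.3 Random choices

A property of independent random variables holds *locally with high probability* (l.h.p.) if it follows from avoiding a family of events such that:

- each event has probability at most $e^{-\Lambda^2}$ and depends on $d^{O(1)}$ variables;
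- each variable affects $d^{O(1)}$ events.

By the Lovász local lemma, $d^{O(1)}$ such properties can be achieved simultaneously. In our applications each event concerns a ball of bounded radius, so the dependency conditions are immediate. For example, by Chernoff's bound, a set containing edges independently with probabilities at most a moderate $\theta$ is l.h.p. $4\theta$-sparse.

We need random partitions with exactly prescribed class sizes $n_1,\dots,n_t$, where $t\le d$, of a set $X\subseteq V$ with $|X|/N$ moderate. The Hajnal–Szemerédi theorem gives an equitable colouring of any graph with any number of colours exceeding its maximum degree. So we can split $X$ into blocks of size between $d^{20}$ and $2d^{20}$, with vertices of the same block at distance more than 100.

Round the matrix $(|B|n_j/|X|)$, indexed by blocks $B$ and classes $j$, to integers while keeping its row and column sums. Partition each block uniformly at random with the resulting class sizes, independently of other blocks. This is what *random partition* means below, and the blocks are its variables.

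The classes of the vertices in a ball of radius 50 are independent. A vertex lies in a given union $X'$ of classes with probability $|X'|/|X|\pm d^{-19}$.

## 3. Good triples

### 3.1 Scaffolds

Let $J$ be a connected subgraph of $M$ of bounded size, with its vertices viewed as sets. A transposition $\tau=(a\ b)$ is *fresh* if $a$ belongs to all vertices of $J$ and $b$ belongs to none. There are $(1-o(1))d^2$ fresh transpositions.

Each $x\in J$ is joined to $\tau x$ by a unique path of length two, its *rung*. The rungs are disjoint. The *doubling* of $J$ by $\tau$ is the union of $J$, $\tau J$ and all the rungs.

A *scaffold* on a subtree $T\subseteq M$ with at most eight vertices is a sequence of doublings $T=J_0\subset J_1\subset\dots\subset J_{11}$. Its vertices and edges outside $T$ are *new*. Let $c_0\ge10$ be an absolute upper bound on the total number of vertices and edges of a scaffold.

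A uniformly random scaffold is obtained by choosing each transposition uniformly. It has the following property.

> **(S)** Given $J_j$, the next rung at a vertex equals any given path of length two with probability at most $2/d^2$. The next image of an edge is opposite to it, and equals any given edge with probability at most $2/d^2$.

Hence it has a new edge in a given $\delta$-sparse set with probability $O(\delta)$. It has a new vertex in a given set $Z$ with probability $O(\|P1_Z\|_\infty)$.

For $X,Y\subseteq V$ and $R\subseteq E(O)$, let $H(X,Y,R)$ be the graph on $X^+\cup Y^-$ whose edges are the lifts of $R$ inside this set.

The triple $(X,Y,R)$ is *$\eta$-rich* if the following holds for **every** subtree $T$ of $M$ with at most eight vertices. At least an $\eta$-fraction of the scaffolds on $T$ have all new vertices in $X^+\cup Y^-$ and all new edges projecting into $R$.

The triple is *good*, with *density* $\varphi$ and *error* $\xi=o(1)$, if:

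- $\varphi$, $|X|/N$ and $|Y|/N$ are moderate, and the triple is $\eta$-rich for some moderate $\eta$;
- $H(X,Y,R)$ has edge weights $w\in[1-\xi,1+\xi]$ summing to $\varphi d|Y|/N$ at each vertex of $X^+$ and to $\varphi d|X|/N$ at each vertex of $Y^-$.

Call a regular spanning subgraph $G\subseteq O$ *almost complete* if $E(O)\setminus E(G)$ is $o(1)$-sparse. Write $d_G$ for its degree. By (S), the triple $(V,V,E(G))$ is then $\frac12$-rich. It is good with density $d_G/d$ and error $0$.

### 3.2 Routing, sampling and deletion

**Lemma 5.** *Let $(X,Y,R)$ be $\eta$-rich and let $H=H(X,Y,R)$. Every $f:V(H)\to\mathbb R$ has an extension $\tilde f$ to $V(M)$ with $\mathcal E(\tilde f)\le10\eta^{-3}\mathcal E_H(f)$, where $\mathcal E_H$ sums over $E(H)$ only. Consequently every $b$ with sum zero supported on $V(H)$ equals $\partial y$ for some $y$ supported on $E(H)$ with $\|y\|_\infty\le10\eta^{-3}\|b\|_*$.*

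*Proof.* For $v\in V(M)$, let $\Gamma_H(v)$ be the set of vertices of $H$ joined to $v$ by a lift of an edge of $R$. Richness for $T=\{v\}$ gives $|\Gamma_H(v)|\ge\eta d$. Let $g(v)$ be the average of $f$ over $\Gamma_H(v)$. Then
$$\mathcal E(g)\le(\eta d)^{-2}\sum_{uv\in E(M)}\ \sum_{u'\in\Gamma_H(u),\,v'\in\Gamma_H(v)}|f(u')-f(v')|.$$
Terms with $u'=v$ or $v'=u$ contribute at most $2d\,\mathcal E_H(f)$ to the sum.

For a path $T=u'uvv'$ and a random fresh $\tau$, the rungs at $u'$ and $v'$ together with $\tau T$ form a path of length seven. If $u',v'\in V(H)$, this path lies in $H$ with probability at least $\eta$. Summed over all paths $T$ of length three in $M$, each edge is used $7k^2$ times in expectation, by edge-transitivity. So the remaining terms contribute at most $7k^2\eta^{-1}\mathcal E_H(f)$.

Thus $\mathcal E(g)\le8\eta^{-3}\mathcal E_H(f)$. Replacing $g$ by $f$ on $V(H)$ adds at most $d\sum_{V(H)}|f-g|\le2\eta^{-1}\mathcal E_H(f)$. This gives $\tilde f$.

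Finally, $|\langle b,f\rangle|=|\langle b,\tilde f\rangle|\le10\eta^{-3}\|b\|_*\mathcal E_H(f)$. Apply this to indicator functions and use the max-flow min-cut theorem. ∎

In the next lemma, each of $X'\subseteq X$ and $Y'\subseteq Y$ is a union of classes of a random partition, or an intersection of two such sets from independent partitions. Either may be the whole set. The set $R'\subseteq R$ contains edges independently.

**Lemma 6.** *Let $(X,Y,R)$ be $\eta$-rich, with $\eta$ moderate, and good with density $\varphi$ and error $\xi$. Suppose the membership probabilities of $X',Y',R'$ are $p_X,p_Y,p_R\ge\theta$, up to errors $d^{-18}$, where $\theta$ is moderate. Then l.h.p. $(X',Y',R')$ is $\frac12\eta\theta^{c_0}$-rich and good with density $p_R\varphi$ and error $\xi+d^{-1/3}$. If $X$ is uniform, then l.h.p. so is $X'$.*

*Proof.* Attach the indicator of $v\in X'$ to $v^+$ and that of $v\in Y'$ to $v^-$. These and the edge indicators are independent within any ball of radius 30 in $M$.

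*Richness.* We use Hoeffding's averaging argument [5]. Fix $T$. Order the elements lying in all vertices of $T$, and also those lying in none. Taking consecutive groups of eleven from both orders gives $\Omega(d)$ scaffolds with disjoint new vertices and edges. They survive the sampling independently.

The overall fraction of surviving scaffolds is the average, over all orderings, of the surviving fraction among these. By convexity of the exponential, it deviates from its mean by $\zeta$ with probability at most $2e^{-\Omega(\zeta^2d)}$. The mean is at least $(1-o(1))\eta\theta^{c_0}$.

*Uniformity.* By (1) and Hoeffding's inequality, l.h.p. $\|P^{12}(1_{X'}-p_X1_X)\|_\infty\le d^{-2}$. Averaging gives $|X'|=p_X|X|\pm d^{-2}N$, and uniformity follows. The same applies to $Y'$.

*Weights.* Let $w_0$ be the restriction of $w$ to $H(X',Y',R')$. Define
$$b=\partial w_0-p_Rp_Y\varphi d\frac{|Y|}N1_{X'^+}+p_Rp_X\varphi d\frac{|X|}N1_{Y'^-}.$$
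Each $b(v)$ has mean $O(d^{-16})$, and l.h.p. $\|b\|_\infty\le d^{0.6}$.

Changing one indicator changes $b$ by $O(d)$ at $O(d)$ vertices, and each value of $b$ depends on $O(d)$ indicators. Let $c_i$ be the resulting bound on the effect of indicator $i$ on $P^{12}b(v)$. Then $\sum c_i=O(d^2)$, and $\max c_i\le d^{-4+o(1)}$ by (1). So $\sum c_i^2\le d^{-2+o(1)}$, and McDiarmid's inequality gives $\|P^{12}b\|_\infty\le d^{-1/2}$ l.h.p.

Now replace $p_X|X|$ and $p_Y|Y|$ by $|X'|$ and $|Y'|$ in the definition of $b$. This changes $b$ by $O(1/d)$ pointwise and makes its sum zero. Lemma 4(a) gives $\|b\|_*=O(d^{-0.4})$. By Lemma 5 we can correct $w_0$ by changing each weight by at most $d^{-1/3}$. ∎

Call $Z\subseteq V$ *$\kappa$-even* if $P1_Z\le\kappa$ and, for all $f$ and each sign,
$$\sum_{z\in Z^\pm}\operatorname{osc}_f(z)\le\kappa\mathcal E(f)/d,\qquad\Big|\sum_{z\in Z^\pm}(Pf(z)-\bar f)\Big|\le\kappa\mathcal E(f)/d.$$

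**Lemma 7.** *Let $(X,Y,R)$ be good and $\eta$-rich, with $\eta$ moderate and $X,Y$ uniform. Let $Z$ be $\kappa$-even with $\kappa=o(\eta^3)$. Deleting $Z$ from one or both of $X,Y$, in each case from a set containing $Z$, leaves a good triple of the same density.*

*Proof.* By (S), richness decreases by $O(\kappa)$. Delete $Z$ from $Y$ and restrict $w$. The sums on $(Y\setminus Z)^-$ remain correct. The shortfall at $u\in X^+$ is $b(u)=\sum_{z\in Z^-}w(uz)-\varphi d|Z|/N$. We have
$$\langle b,f\rangle=\sum_{z\in Z^-}\sum_uw(uz)\big(f(u)-Pf(z)\big)+\frac{\varphi d|X|}N\sum_{Z^-}(Pf-\bar f)-\frac{\varphi d|Z|}N\sum_{X^+}(f-\bar f).$$
Each term is $O(\kappa\mathcal E(f))$, by evenness, Lemma 4(c) and $|Z|\le\kappa N$. Lemma 5 corrects the weights with changes $O(\kappa\eta^{-3})=o(1)$.

Uniformity was used only through the first estimate of Lemma 4(c). That estimate also holds for $Y\setminus Z$, by evenness and $\|f-Pf\|_1\le2\mathcal E(f)/d$. So we may then delete $Z$ from $X$ as well. ∎

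## 4. Rounding

Call a good triple *balanced* if $|X|=|Y|$. Then $x=wN/(\varphi d|X|)$ is a fractional perfect matching of $H=H(X,Y,R)$, with $1/(2d)\le x\le d^{-1+o(1)}$. For $W\subseteq V(H)$, let $\operatorname{cut}(W)$ be the $x$-weight of the edges leaving $W$. Call $W$ *basic* if it is nonempty, $H[W]$ is connected, and $|W|\le|V(H)|/2$.

**Lemma 8.** *Every basic set $W$ satisfies $\operatorname{cut}(W)\ge\max(|W|/d^2,1/48)$. For each integer $m\ge1$, a vertex $v$ lies in at most $d^{O(m)}$ basic sets with $\operatorname{cut}(W)\le m$.*

*Proof.* Extend $1_W$ by Lemma 5 and apply (2). This gives $|W|\le40\eta^{-3}d\operatorname{cut}(W)\le d^2\operatorname{cut}(W)$.

Let $Q$ be the symmetric stochastic matrix on $V(H)$ defined by $x$. Then
$$\|Q^{12}1_W-1_W\|_1\le24\operatorname{cut}(W).\tag{4}$$
If $\operatorname{cut}(W)<1$, then $|W|\le d^2$, so $Q^{12}1_W\le\frac12$ by (1). Now (4) gives $\operatorname{cut}(W)\ge1/48$.

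Suppose $\operatorname{cut}(W)\le m$. Keep each vertex of $W$ independently with probability $d^{-3}$, obtaining $W'$, and put $g=d^3Q^{12}1_{W'}$. Then $\mathbb E|W'|\le m/d$, and by (1),
$$\mathbb E\|g-Q^{12}1_W\|_2^2\le d^3|W|d^{-6+o(1)}\le m.$$
So some $W'$ has $|W'|\le3m/d$ and squared error at most $3m$. By (4), the set $W_0=\{g\ge\frac12\}$ satisfies
$$|W\triangle W_0|\le4\|g-1_W\|_2^2\le216m.$$

There are at most $(2N+1)^{3m/d}=e^{O(m)}$ choices for $W'$, and $W'$ determines $W_0$. Since $|W_0|=O(d^2m)$, there are $d^{O(m)}$ choices for $W_0\setminus W$.

Finally, explore $W$ from $(W\cap W_0)\cup\{v\}$, scanning the edges at known vertices in a fixed order. There are at most $d^3m$ scans, and at most $216m$ of them find a new vertex of $W$. Specifying those scans determines $W$, and can be done in $d^{O(m)}$ ways. ∎

A *request* $\alpha$ consists of a balanced triple, with graph $H_\alpha$ and fractional matching $x_\alpha$, an integer $r_\alpha$, and a number $\varepsilon_\alpha\in(0,\frac12]$ with $\varepsilon_\alpha^2r_\alpha\ge\Lambda^3$. For $e\in E(O)$, let $x_\alpha(e)$ be the sum of $x_\alpha$ over the lifts of $e$. Consider at most $d^2$ requests such that
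$$\sum_\alpha(1+\varepsilon_\alpha)r_\alpha x_\alpha(e)\le1\qquad\text{for all }e\in E(O).\tag{5}$$

Each edge $e$ independently selects at most one of the following outcomes. For each $\alpha$ and each lift $\tilde e\in E(H_\alpha)$, the lift becomes

- *forced for $\alpha$* with probability $(1-\varepsilon_\alpha)r_\alpha x_\alpha(\tilde e)$;
- *optional for $\alpha$* with probability $2\varepsilon_\alpha r_\alpha x_\alpha(\tilde e)$.

**Lemma 9.** *With positive probability, every $H_\alpha$ has a connected $r_\alpha$-regular spanning subgraph consisting of all its forced edges and some of its optional edges. We may also require any $d^{O(1)}$ properties of this experiment that hold l.h.p.*

*Proof.* Fix a request and drop its index. Let $F_1$ and $F_2$ be its forced and optional edges, and put $c_1=(1-\varepsilon)r$ and $c_2=2\varepsilon r$.

Edges leaving a basic set $W$ are of two kinds, according to the sign of their end in $W$. We require that, for $i=1,2$, the number of $F_i$-edges of each kind is within $\Lambda\sqrt{c_i}\operatorname{cut}(W)$ of its mean. Put $m=\lceil\operatorname{cut}(W)\rceil$. By Chernoff's bound and Lemma 8, this fails with probability at most $8e^{-\Lambda^2m/144}$, and it depends on at most $d^3m$ variables.

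Apply the asymmetric local lemma, giving this event weight $e^{-\Lambda^{3/2}m}$. Treat the additional local events as having $m=1$. By Lemma 8, the events involving any one variable have total weight at most $\sum_{m\ge1}d^{O(m)}e^{-\Lambda^{3/2}m}=d^{-\omega(1)}$. Thus the product of $1-\text{weight}$ over the neighbours of an event is at least $e^{-m}$, and the local lemma applies.

The estimates extend to all $W\subseteq V(H)$ by taking complements and summing over components. In particular $F_1$ crosses every cut.

Put $b=\partial(rx-1_{F_1}-\frac121_{F_2})$. Since $r=c_1+c_2/2$, every $W$ satisfies
$$\Big|\sum_{v\in W}b(v)\Big|\le3\Lambda\sqrt r\operatorname{cut}(W)\le\tfrac12\varepsilon r\operatorname{cut}(W).$$
At least $\varepsilon r\operatorname{cut}(W)$ edges of $F_2$ leave $W$. By max-flow min-cut, $b=\partial y$ for some $y$ on $F_2$ with $|y|\le\frac12$. The weighting $1_{F_1}+\frac121_{F_2}+y$ has all vertex sums equal to $r$. Integrality finishes the proof. ∎

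## 5. Switches

A *switch* consists of a hexagon $v_1\dots v_6$ and three paths of even length: $Q_1$ from $v_2$ to $v_4$, $Q_2$ from $v_2$ to $v_6$, and $Q_3$ from $v_3$ to $v_5$. Their interiors are disjoint from each other and from the hexagon.

Let $(F_i)$ be edge-disjoint spanning subgraphs of $O$. A switch is a *switch for $F_i$* if:

- $F_i$ contains $v_1v_2$, $v_3v_4$, $v_5v_6$ and $Q_1$;
- one other graph $F_j$ contains $v_2v_3$, $v_4v_5$, $v_6v_1$, $Q_2$ and $Q_3$.

The family is *linked* if there is a collection of edge-disjoint switches such that each $F_i$, together with the hexagons of the switches for $F_i$, is connected and non-bipartite.

**Lemma 10.** *The union of a linked family of 2-factors decomposes into Hamilton cycles of $O$. Its preimage in $M$ decomposes into Hamilton cycles of $M$.*

*Proof.* To *flip* a switch, exchange its hexagon edges between $F_i$ and $F_j$.

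In $F_j$, the path $v_1v_6Q_2v_2v_3Q_3v_5v_4$ becomes $v_1v_2Q_2v_6v_5Q_3v_3v_4$. It has the same ends and the same vertices, so the vertex sets of the cycles of $F_j$ do not change.

In $F_i$, the paths $v_1v_2Q_1v_4v_3$ and $v_5v_6$ become $v_3v_2Q_1v_4v_5$ and $v_6v_1$. If the two old paths lay on different cycles, those cycles merge. All other switches remain intact.

Flip unused switches as long as one of them merges two cycles. At the end, each original cycle of $F_i$ and each hexagon of a switch for $F_i$ has all its vertices on one cycle of the new $F_i$. By connectivity, that cycle is Hamiltonian.

Each switch is bipartite, so it lifts to two switches in $M$. A connected non-bipartite graph has a connected double cover. The same argument therefore applies in $M$. ∎

## 6. Linked packings

For a moderate $\varepsilon\le1/\Lambda$, define
$$D=\lceil\Lambda^4\rceil,\quad r=\lceil\Lambda^3/\varepsilon^2\rceil,\quad\beta=\varepsilon\Lambda^{-5},\quad\eta=\beta^{c_0+1},\quad p=\frac{\eta^4}{rD^6},\quad n=\lfloor pN\rfloor.\tag{6}$$
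For disjoint $X,Y\subseteq V$ of equal size, an *$(X,Y)$-system* is a union of $|X|$ disjoint paths from $X$ to $Y$ covering $V$.

**Proposition 11.**

(A) *Let $G$ be almost complete, of even degree. Then $G$ contains a linked family of 2-factors whose removal leaves a $2\lceil2\varepsilon d\rceil$-regular, $O(\varepsilon)$-sparse graph.*

(B) *Let $R\subseteq E(O)$. For $g\in\mathcal G$, let $V=X_g\cup Y_g\cup V_g$ be partitions with $|X_g|=|Y_g|=n$ and $V_g$ uniform. Suppose $(X_g,V_g,R)$, $(V_g,Y_g,R)$ and $(V_g,V_g,R)$ are good with density $1-o(1)$, and the last is $\frac15$-rich. Let $\rho\ge\sqrt d$ be an integer with $|\mathcal G|\rho\le p^2d$. Then $R$ contains a linked family consisting of $\rho$ many $(X_g,Y_g)$-systems for each $g$, whose union is $o(1)$-sparse.*

*Proof.* We prove both parts together and call the graphs to be built *colours*. In (A), put $R=E(G)$; there are $m=d_G/2-\lceil2\varepsilon d\rceil$ colours. Split the colours into *batches* of size $r$ or $r+1$. In (B), all colours of a batch have the same $g$. Order each batch cyclically.

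**Step 1: zones.** Split $R$ into $R_0$ and $R_1$, putting each edge in $R_0$ independently with probability $\varepsilon$. Let $q=3D$. Independently for each batch, take a random partition of $V$ in (A), or of $V_g$ in (B), into the following *zones*:

- $S,A_0,\dots,A_q$, each of size $n$, with union $U$;
- $W$ and $C'$, each of size $\lfloor\beta N\rfloor$;
- the remainder $C$.

By Lemma 6 and Chernoff's bound, we can fix an outcome with these properties.

1. All zones are uniform. For any zones $\Pi,\Pi'$ of a batch, possibly equal, $(\Pi,\Pi',R_1)$ is good with density $1-o(1)$. In (A) the density is $\varphi=(1-\varepsilon)d_G/d$ and the error is $d^{-1/3}$. In (B), $(X_g,S,R_1)$ and $(C',Y_g,R_1)$ are also good with density $1-o(1)$.
2. The triple $(W,W,R_0)$ is $\eta$-rich, as is $(\Pi,\Pi',R_1)$ for $\Pi,\Pi'\in\{C,C',W\}$. The set $R_0$ is $4\varepsilon$-sparse.
3. In each batch, $P1_U=O(Dp)$ and $h(1_{E(O[U])})=O(D^2p^2d^2)$. Each vertex lies in $U$ for $O(Dpd/r)$ batches.
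4. In (A), let $B$ be the number of batches. For any adjacent $u,v$ and any zone types $\Pi,\Pi'$, the number of batches with $u\in\Pi$ and $v\in\Pi'$ is $(1\pm d^{-1/3})B|\Pi||\Pi'|/N^2$.

For the bound on $h$ in property 3, use Chernoff's bound for the opposite edges and the bound on $P1_U$ for the others. In (B), the last assertion of property 3 holds because there are at most $p^2d/r$ batches.

**Step 2: anchors.** For each batch separately, apply Lemma 9 to $(S,S,R_1)$ and all $(S,A_j,R_1)$, with $r_\alpha=D$ and $\varepsilon_\alpha=\frac12$. Each edge is selected with probability $O(D/(pd))$, so (5) holds. By König's theorem we obtain:

- bijections $a_j:S\to A_j$ with $a_j(s)$ adjacent to $s$;
- permutations $\sigma_1,\dots,\sigma_D$ of $S$ with $\sigma_l(s)$ adjacent to $s$.

The graph on $S$ with edges $s\sigma_l(s)$ is connected and non-bipartite, since its double cover is connected.

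Call the edges $sa_j(s)$ and $s\sigma_l(s)$ *anchors*. By property 3, we may require that the anchors of each batch have $h=O(D^3pd)$. Anchors only guide the construction and are not reserved for any colour.

**Step 3: planting switches.** A *task* is a triple $(i,l,s)$, where $i$ is a colour, $l\in[D]$, and $s$ lies in the zone $S$ of the batch of $i$. Put $t=\sigma_l(s)$. The *tree* of the task consists of the edge $st$, the edges $sa_j(s)$ for $3l-3\le j\le3l$, and the edges $ta_{3l-2}(t)$ and $ta_{3l-1}(t)$.

For each task, independently choose $D$ *candidates*. Each is uniform among the scaffolds on its tree with new vertices in $W$ and new edges in $R_0$.

We estimate how often vertices and edges are used. First suppose the candidates were unconditioned uniform scaffolds. Within one batch, let $\mu_j(v)$ and $\nu_j(e)$ be the expected numbers of candidates whose graph $J_j$ contains $v$ and $e$, respectively. A vertex lies in $O(rD)$ trees and an anchor in $O(r)$ trees. Therefore
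$$\mu_0=O(rD^2)1_U,\qquad P\mu_0=O(rD^3p),\qquad h(\nu_0)=O(rD^4pd).$$
By (S), we have $\mu_{j+1}-\mu_j\le4\|P\mu_j\|_\infty$ and
$$(\nu_{j+1}-\nu_j)(uv)\le\frac{2h(\nu_j)}{d^2}+\frac2d\big(\mu_j(u)+\mu_j(v)+2\|P\mu_j\|_\infty\big).$$
For any $\mu\ge0$, the edge function $uv\mapsto(\mu(u)+\mu(v))/d$ has $h=O(d\|P\mu\|_\infty)$. This follows from the description of $\operatorname{Hex}(e)$. Induction over the eleven doublings now gives $\mu_{11}-\mu_0=O(rD^3p)$, $h(\nu_{11})=O(rD^4pd)$ and
$$(\nu_{11}-\nu_0)(uv)=O\Big(\frac{rD^4p+rD^2(1_U(u)+1_U(v))}d\Big).$$
By property 3, the last expression sums to $O(D^4p)$ over all batches.

Conditioning multiplies these bounds by at most $1/\eta$. Put $\kappa=rD^4p/\eta=\eta^3/D^2$. By Chernoff's bound, l.h.p.:

- within each batch, each vertex is new in at most $\Lambda^3$ candidates;
- over all batches, each edge is new in at most $\Lambda^3$ candidates;
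- the new edges of each batch, counted with multiplicity, have $h=O(\kappa d)$.

Fix such an outcome. Two candidates *conflict* if they share a new edge, or if they belong to the same batch and share a new vertex. Each conflicts with at most $c_0\Lambda^3\le D/2$ others. Haxell's theorem [4] states that a graph of maximum degree $\Delta$, partitioned into classes of size at least $2\Delta$, has an independent transversal. So we can choose one scaffold per task without conflicts.

We now build a switch in each chosen scaffold. The graph $J_1$ contains a hexagon. Let $v_1\dots v_6$ be its image under the second transposition; all its vertices are new.

For each $j\ge3$, any two vertices of $J_2$ are joined by a path whose edges and inner vertices lie in $J_j\setminus J_{j-1}$: take their rungs and a path in the new copy of $J_{j-1}$. Using $j=3,\dots,11$, we obtain nine internally disjoint paths. Three of them are $Q_1,Q_2,Q_3$, which have even length because $M$ is bipartite. The other six join the hexagon to the tree, so as to form the paths
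$$\begin{aligned}
&a_{3l-3}(s)\cdots v_1v_2Q_1v_4v_3\cdots a_{3l-2}(s)&&\text{in colour }i,\\
&a_{3l-2}(t)\cdots v_5v_6\cdots a_{3l-1}(t)&&\text{in colour }i,\\
&a_{3l-1}(s)\cdots v_1v_6Q_2v_2v_3Q_3v_5v_4\cdots a_{3l}(s)&&\text{in colour }i+1.
\end{aligned}$$
All these scaffolds are isomorphic, and we use the same pattern in each.

For every colour $i$, every $s\in S$ and every $j\in[q]$, we have built exactly one path of colour $i$ from $a_{j-1}(s)$ to $a_j(s)$. They concatenate to $n$ disjoint *core paths* from $A_0$ to $A_q$, one for each $s$. They use only edges of $R_0$.

*The core paths of colour $i$, together with the hexagons of its switches, form a connected non-bipartite graph.* Connectivity holds because the hexagon of $(i,l,s)$ joins the core paths of $s$ and $\sigma_l(s)$. Suppose the graph were bipartite. Each scaffold is bipartite and contains its tree. Hence all the $a_j(s)$ for a given $s$ would lie on one side, and those for $\sigma_l(s)$ on the other. This contradicts Step 2.

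Let $Z_i$ be the set of vertices of $W$ on the core paths of colour $i$. We claim that $Z_i$ is $O(D\kappa)$-even.

It is a disjoint union of $O(D)$ sets of the form $Z=\{z(s):s\in S\}$. Here $z(s)$ is a fixed vertex of the pattern in the scaffold of $(i',l,s)$, for fixed $l$ and fixed $i'\in\{i-1,i\}$. Join $s$ to $z(s)$ by the same path in each scaffold, allowing anchor edges. The edge multiplicity $\nu$ of these paths satisfies $h(\nu)=O(\kappa d)$. In particular $P1_Z\le2h(\nu)/d=O(\kappa)$.

Fix a sign, and lift the paths so that they end in $Z^\pm$. They have equal length, so their starting points form one of the sets $S^+,S^-$; call it $S^*$. By (3),
$$\sum_{Z^\pm}\operatorname{osc}_f=O(\kappa\mathcal E(f)/d),\qquad\sum_{Z^\pm}Pf-\sum_{S^*}Pf=O(\kappa\mathcal E(f)/d).$$
Lemma 4(c) gives $\sum_{S^*}(Pf-\bar f)=O(Dp\,\mathcal E(f)/d)$, and $Dp\le\kappa$. This proves the claim.

Put $W_i=W\setminus Z_i$. Its size is $(1-o(1))\beta N$ and does not depend on $i$. Since $D\kappa=o(\eta^3)$, Lemma 7 shows that $(C,W_i,R_1)$, $(W_i,W_i,R_1)$ and $(W_i,C',R_1)$ are good.

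**Step 4: covering the other vertices.** Do the following independently for each $\Pi\in\{C,C'\}$ of each batch, and for each $\Pi=W_i$.

Split $\{1,\dots,|\Pi|-n\}$ into intervals $I$ of length between $n/3$ and $n$. The intervals $I$ and $I+n$ cut $\{1,\dots,|\Pi|\}$ into $O(1/p)$ pieces. Take a random partition of $\Pi$ with one class for each piece, of the same size. Write $\Pi[I]$ for the vertex set corresponding to $I$. Write $\Pi^{\rm first}$ and $\Pi^{\rm last}$ for the sets corresponding to the first and last $n$ positions.

Every position in $I+n$ exceeds every position in $I$. Hence any perfect matchings from $\Pi[I]$ to $\Pi[I+n]$, one for each $I$, form $n$ disjoint paths from $\Pi^{\rm first}$ to $\Pi^{\rm last}$ covering $\Pi$.

We make two kinds of requests, all with edge set $R_1$.

- *Shared requests.* For each batch, request all pairs $(\Pi[I],\Pi[I+n])$ with $\Pi\in\{C,C'\}$. Take $r_\alpha$ to be the batch size and $\varepsilon_\alpha=\varepsilon$.
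- *Private requests.* For each colour $i$, take $r_\alpha=D$ and $\varepsilon_\alpha=\frac12$. Request $(S,A_0)$, $(A_q,C^{\rm first})$, $(C^{\rm last},W_i^{\rm first})$, all pairs $(W_i[I],W_i[I+n])$, and $(W_i^{\rm last},C'^{\rm first})$. In (A), add $(C'^{\rm last},S)$. In (B), add $(X_g,S)$ and $(C'^{\rm last},Y_g)$.

By Lemma 6, l.h.p. all these triples are good. They are balanced by construction. We check (5).

In (B), each vertex of $M$ lies in at most one request per colour, and $x_\alpha=O(1/(pd))$. There are at most $p^2d$ colours, so the left side of (5) is $O(Dp)=o(1)$.

In (A), fix a lift $u^+v^-$ of an edge $e\in R_1$. Consider a shared request whose sides have size $\ell$ and lie in the zone $\Pi$. If it contains $u^+v^-$, it gives this edge weight $(1+O(d^{-1/3}))N/(\varphi d\ell)$. Given $u,v\in\Pi$, it contains the edge with probability $(\ell/|\Pi|\pm d^{-19})^2$. By property 4, the expected weight summed over the corresponding requests of all batches is
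$$(1+O(d^{-1/3}))\frac{B\ell}{\varphi dN}.$$
For private requests, taking one per batch, the same calculation gives this upper bound up to a constant factor.

The sizes $\ell$ sum to $(1-O(\beta))N$ over the shared requests of a batch, and to $O(\beta N)$ over the private requests of a colour. Batches are independent, and each contributes at most $\Lambda^{O(1)}/d$ to (5). Hoeffding's inequality therefore gives, l.h.p.,
$$\sum_{\rm shared}r_\alpha x_\alpha(e)=(1+o(\varepsilon))\frac{2m}{\varphi d}=1-(3+o(1))\varepsilon,\qquad\sum_{\rm private}r_\alpha x_\alpha(e)=O(D\beta)=o(\varepsilon).$$
So (5) holds. Moreover, each edge of $R_1$ is forced for a shared request with probability $1-O(\varepsilon)$.

Fix such partitions and apply Lemma 9. In (A), require also that the edges of $R_1$ not forced for a shared request form an $O(\varepsilon)$-sparse set. In (B), require that all selected edges form an $o(1)$-sparse set.

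By König's theorem, split each shared regular graph into perfect matchings, one for each colour of its batch. Take one perfect matching from each private regular graph.

Together with the core paths, these matchings make each colour a 2-factor in (A), or an $(X_g,Y_g)$-system in (B). Every component contains a core path, so the family is linked by Step 3. The sparsity assertions follow because $R_0$ is $4\varepsilon$-sparse and all forced shared edges are used. ∎

## 7. Proof of Theorem 1

If $d$ is even, let $G=O$. If $d$ is odd, then $N$ is even. Take a random partition $V=X\cup Y$ into halves and a random edge set $R$ with probability $1/\Lambda$. Then l.h.p. $R$ is $o(1)$-sparse and $(X,Y,R)$ is good. By integrality, $R$ contains a perfect matching of $O$. Remove it to obtain $G$.

In both cases $G$ is almost complete and has even degree. By Lemma 10, it suffices to decompose $G$ into a linked family of 2-factors.

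Let $p$ and $n$ be given by (6) with $\varepsilon=1/\Lambda$. Put
$$K=\lceil\Lambda^3/p^2\rceil,\quad\theta_3=p/K^2,\quad\theta_2=\theta_3^{4c_0},\quad\theta_1=\theta_2^{4c_0},\quad\delta=\theta_1^{4c_0},\quad\lambda=\lceil2\delta d\rceil.$$
The numbers $\theta_i$ and $\delta$ are moderate.

Proposition 11(A), applied with $\delta$ in place of $\varepsilon$, gives a $2\lambda$-regular, $O(\delta)$-sparse spanning subgraph $L_0\subseteq G$. We discard the 2-factors. The graph $L_0$ is a placeholder for the eventual leftover. The graph $G_0=G-L_0$ is almost complete.

**Reservoirs.** For $g=0,\dots,K$, take independent random partitions $V=X_g\cup Y_g\cup V_g$ with $|X_g|=|Y_g|=n$. Put $U_g=X_g^+\cup Y_g^-$. Independently assign each edge of $G_0$ to exactly one of the following sets:

- $R_g$, for $0\le g\le K$, with probability $\theta_3$ each;
- $R_{gg'}$, for ordered pairs $g\ne g'$, with probability $\theta_2$ if $0\in\{g,g'\}$ and $\theta_1$ otherwise;
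- $R$, with the remaining probability $1-o(1)$.

Write $H_g=H(X_g,Y_g,R_g)$ and $H_{gg'}=H(X_g\cap X_{g'},Y_g\cap Y_{g'},R_{gg'})$. By Lemma 6 and Chernoff's bound, we can fix an outcome with these properties.

(a) The triple of $H_g$ is good and $\frac14\theta_3^{c_0}$-rich, with density $\theta_3d_{G_0}/d$. For $g\ge1$, the triples of $H_{g0}$ and $H_{0g}$ are good and $\frac14\theta_2^{c_0}$-rich, with equal densities.

(b) The partitions and $R$ satisfy the hypotheses of Proposition 11(B).

(c) Each reservoir chosen with probability $\theta_i$ is $4\theta_i$-sparse.

(d) Every edge of $M$ lies inside some $U_g$ with $g\ge1$.

(e) For distinct $g,g'\ge1$, every vertex of $H_{gg'}$ has at least $\lambda$ neighbours in $U_0$ in that graph.

For (d), the failure probability for an edge is at most $(1-p^2/2)^K$. For (e), the expected number of such neighbours is $(1-o(1))\theta_1p^3d$, which is much larger than $\lambda$.

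We can *distribute* any $2\lambda$-regular spanning subgraph $L\subseteq O$ as follows. Take an Eulerian orientation and lift each arc $u\to v$ to $u^+v^-$. This gives a $\lambda$-regular spanning subgraph of $M$. Using (d), split it into $L^1,\dots,L^K$ with $L^g$ inside $U_g$. Put $L^0=\emptyset$.

**The absorber.** Distribute $L_0$, and let $\rho=\lfloor\theta_3d_{G_0}n/(2N)\rfloor$. For each $g$, the edge set
$$\Delta_g=L_0^g\cup\bigcup_{g'\ne g}E(H_{gg'})$$
lies inside $U_g$ and projects to an $O(K\theta_2)$-sparse set.

Scale the weights of $H_g$ to have vertex sums $\rho$. They become $\frac12+o(1)$. By Lemmas 4(b) and 5, we can cancel $\partial1_{\Delta_g}$ by changing each weight by $O(K\theta_2\theta_3^{-3c_0})=o(1)$. By integrality, $\Delta_g$ extends by edges of $H_g$ to a $\rho$-regular graph $B_g$ on $U_g$.

Let $\Omega$ be the projection of $\bigcup_g(B_g\setminus L_0^g)$. No edge of $O$ occurs twice here, because the reservoirs are disjoint and $X_g\cap Y_g=\emptyset$. The graph $\Omega$ is $o(1)$-sparse, and
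$$\deg_\Omega(v)=\rho\,|\{g:v\in X_g\cup Y_g\}|-2\lambda.\tag{7}$$

**Claim.** *Let $L$ be a $2\lambda$-regular, $O(\delta)$-sparse spanning subgraph of $O$, edge-disjoint from $\Omega$. Then $\Omega\cup L$ decomposes into $\rho$ perfect matchings between $X_g$ and $Y_g$ for each $g=0,\dots,K$.*

*Proof.* Distribute $L$ and put $B'_g=(B_g\setminus L_0^g)\cup L^g$. The projections of these graphs partition $\Omega\cup L$. For every $v\in V(M)$,
$$\sum_g\deg_{B'_g}(v)=\sum_g\deg_{B_g}(v).\tag{8}$$
We move edges between the graphs $B'_g$ until each is $\rho$-regular on $U_g$. Such moves preserve (8).

First consider $v\notin U_0$. Its total surplus over the graphs $B'_g$ equals its total deficit, and is at most $\lambda$. While $v$ has a surplus in $B'_g$ and a deficit in $B'_{g'}$, take an edge of $H_{gg'}$ joining $v$ to $U_0$ and move it from $B'_g$ to $B'_{g'}$. By (e) there are enough such edges. Each has only one end outside $U_0$, so different vertices $v$ do not interfere. All degrees outside $U_0$ are now correct.

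Next fix $g\ge1$ and put $b=\partial(1_{B_g}-1_{B'_g})$. This is supported on $U_g\cap U_0$. The graphs $B_g$ and $B'_g$ differ only in lifts of $L$, $L_0$ and the reservoirs of probability $\theta_1$. So $\|b\|_*=O(K^2\theta_1)$ by Lemma 4(b). By Lemma 5, $b=\partial y$ for some $y$ on $H_{0g}$ with
$$\|y\|_\infty=O(K^2\theta_1\theta_2^{-3c_0})=o(1).$$

The weightings $w_{0g}$ and $w_{g0}$ from (a) have the same vertex sums. Hence $z=y+\frac12w_{0g}-\frac12w_{g0}$ also satisfies $\partial z=b$. Its values lie in $[0,1]$ on $H_{0g}$ and in $[-1,0]$ on $H_{g0}$. Take an integral solution within these bounds. Move its edges of value $1$ from $B'_0$ to $B'_g$, and its edges of value $-1$ from $B'_g$ to $B'_0$. Now $B'_g$ is $\rho$-regular on $U_g$.

These moves use different edges for different $g$. Once they are all made, (8) shows that $B'_0$ is $\rho$-regular on $U_0$. König's theorem proves the claim. ∎

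**Completion.** We have $\rho\ge\sqrt d$ and $(K+1)\rho\le p^2d$. By (b) and Proposition 11(B), the set $R$ contains a linked family of $\rho$ many $(X_g,Y_g)$-systems for each $g$, with $o(1)$-sparse union.

Remove these systems and $\Omega$ from $G$, and call the result $G'$. By (7), $G'$ is regular of even degree $d_G+2\lambda-2(K+1)\rho$. It is almost complete.

Apply Proposition 11(A) to $G'$ with parameter $\delta$. This gives a linked family of 2-factors and a $2\lambda$-regular, $O(\delta)$-sparse leftover $L$.

By the claim, $\Omega\cup L$ splits into one perfect matching between $X_g$ and $Y_g$ for each $(X_g,Y_g)$-system. Adding these matchings turns the systems into 2-factors, and the family remains linked. The two linked families together decompose $G$. Lemma 10 proves Theorem 1 for both $O_k$ and $M_k$. ∎

## 8. Proof of Theorem 3

The upper bound $d^{|V(G)|}$ is trivial. For the lower bound, run the construction of Proposition 11(A) with $\varepsilon=1/\Lambda$ on the almost complete graph from the start of Section 7. Fix one colour.

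Replace its matching in each shared request $\alpha$ by an arbitrary perfect matching of $H_\alpha$. The result is a 2-factor in which every cycle contains a core path. Flipping switches for this colour, as in Lemma 10, turns it into a Hamilton cycle and changes only edges of $R_0$. Different choices of matchings therefore give different Hamilton cycles.

Suppose the sides of $H_\alpha$ have size $\ell$. Then $x_\alpha$ is a doubly stochastic $\ell\times\ell$ matrix with entries at most $d^{-1+o(1)}$. By the Egorychev–Falikman theorem, its permanent is at least $\ell!/\ell^\ell\ge e^{-\ell}$. So $H_\alpha$ has at least $d^{(1-o(1))\ell}$ perfect matchings. The sizes $\ell$ sum to $(1-o(1))N$, which proves the result for $O_k$.

In $M_k$, the lifted core paths and hexagons form a connected graph. Each shared request has two lifts, and their matchings can be chosen independently. This gives $d^{(1-o(1))2N}$ Hamilton cycles. ∎

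## References

1. N. Biggs, Some odd graph theory, *Ann. New York Acad. Sci.* 319 (1979), 71–81.
2. D. Bradač and O. Janzer, Hamiltonicity of regular sublinear expanders, arXiv:2605.15043 (2026).
3. P. Gregor, T. Mütze and J. Nummenpalo, A short proof of the middle levels theorem, *Discrete Analysis* 2018:8.
4. P. Haxell, A note on vertex list colouring, *Combin. Probab. Comput.* 10 (2001), 345–347.
5. W. Hoeffding, Probability inequalities for sums of bounded random variables, *J. Amer. Statist. Assoc.* 58 (1963), 13–30.
6. D. Karger, Random sampling in cut, flow, and network design problems, *Math. Oper. Res.* 24 (1999), 383–413.
7. D. Kühn and D. Osthus, Hamilton decompositions of regular expanders: a proof of Kelly's conjecture for large tournaments, *Adv. Math.* 237 (2013), 62–146.
8. G. Meredith and E. Lloyd, The footballers of Croam, *J. Combin. Theory Ser. B* 15 (1973), 161–166.
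9. A. Merino, T. Mütze and Namrata, Kneser graphs are Hamiltonian, arXiv:2212.03918.
10. T. Mütze, Proof of the middle levels conjecture, *Proc. London Math. Soc.* 112 (2016), 677–713.
11. T. Mütze, J. Nummenpalo and B. Walczak, Sparse Kneser graphs are Hamiltonian, *J. London Math. Soc.* 103 (2021), 1253–1275.
12. A. Sapozhenko, On the number of connected subsets with given cardinality of the boundary in bipartite graphs, *Metody Diskret. Analiz.* 45 (1987), 42–70.
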